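# Random spanning trees in nearly linear work and polylogarithmic depth, and Eulerian tours in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample a weighted random spanning tree exactly, with $O(m\log^5 n\log\log n)$ work and $O(\log^4 n\log\log n)$ depth. Earlier samplers achieved nearly linear work or polylogarithmic depth, but not both. The same method samples directed Eulerian tours in $\widetilde O(m)$ time, improving on $\widetilde O(m^{3/2})$. For polynomially bounded weights, it also samples arborescences in $\widetilde O(m)$ time in every digraph that is Eulerian or has polynomial hitting time. For digraphs, we adapt the batched, edge-count-preserving randomization behind the Sachdeva–Zhao parallel Laplacian solver. The new ingredient is a way to draw a whole batch of coins, biased by a determinant, by solving one contractive fixed-point equation.

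## 1. Introduction

For a connected graph with $n$ vertices, $m$ edges and positive weights $w$, let $\mu_w$ be the distribution on spanning trees with $\mu_w(T)\propto\prod_{e\in T}w_e$. In a digraph with root $r$, an *arborescence* is a choice of one out-arc at each vertex other than $r$ such that every vertex leads to $r$. We define $\mu_w$ on arborescences by the same formula. The notation $\widetilde O$ hides powers of $\log m$.

### Previous results

**Spanning trees.** Schild [Sch18] gave an exact sampler running in time $m^{1+o(1)}\beta^{o(1)}$, where $\beta$ is the ratio of the largest to the smallest weight. Anari, Liu, Oveis Gharan, Vinzant and Vuong [ALOVV21] gave an approximate sampler running in time $O(m\log^2 n)$; see also [ALV22]. These algorithms are sequential.

Polylogarithmic depth was achieved by Teng [Ten95] for unweighted graphs and by Anari, Hu, Saberi and Schild [AHSS21] for weighted digraphs. A more general approach appears in [AHL+23, ACV24]. These algorithms use dense matrix computations, and their work is far from linear on sparse graphs.

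Anari and Haqi [AH26] recently achieved polylogarithmically many rounds in the Broadcast Congested Clique. Their algorithm gathers $\widetilde O(n)$ edges on one machine and samples a tree there, so it does not give small parallel depth.

**Arborescences and tours.** Arborescences can be sampled in matrix multiplication time [CMN96] or in the mean hitting time of the random walk [Wil96]. The authors of [AHSS21] note that no almost-linear time algorithm is known. For directed Eulerian tours, the best bound is Anari's recent $\widetilde O(m^{3/2})$ approximate sampler [Ana26].

### New results

We use unit-cost real arithmetic, as is customary for Laplacian solvers, including square roots, floors and uniform random reals. Parallel bounds are for the CREW PRAM.

**Theorem 1.** Given a connected simple graph with arbitrary positive weights $w$, one can sample a spanning tree with law exactly $\mu_w$ using
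$$O(m\log^5 n\log\log n)\ \text{work}\qquad\text{and}\qquad O(\log^4 n\log\log n)\ \text{depth}.$$
The bounds hold in expectation and with high probability.

To our knowledge, this is the first sampler, exact or approximate, with both nearly linear work and polylogarithmic depth.

**Theorem 2.** Fix $\kappa\ge1$. Let $G$ be a digraph with $m$ arcs, positive integer weights at most $m^\kappa$, and a root $r$ reachable from every vertex. Suppose that either

- (a) $G$ is Eulerian, meaning that weighted in-degree equals weighted out-degree at every vertex; or
- (b) from every vertex, the weighted random walk hits $r$ in at most $m^\kappa$ expected steps.

Then one can sample an arborescence within total variation distance $m^{-\kappa}$ of $\mu_w$ in time $\widetilde O(m)$.

**Corollary 3.** Fix $\kappa\ge 1$. In a strongly connected Eulerian directed multigraph with $m$ arcs, one can sample an Eulerian tour within total variation distance $m^{-\kappa}$ of uniform in time $\widetilde O(m)$.

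The directed algorithms are sequential. We do not settle the case of general digraphs with superpolynomial hitting time.

### Approach and credits

Sachdeva and Zhao [SZ23] replace sequential Gaussian elimination by $O(\log n)$ batched rounds. Each round replaces the graph by a random graph that is correct in expectation and has *no more edges*. The new edges are walks through the eliminated vertices, and no sparsifier is needed.

We follow this plan for arborescences: a round eliminates a block of vertices and replaces them by walks through the block. Our spanning tree sampler also works in rounds, each of which reweights all edges at once. In both cases the number of edges does not grow.

The obstacle is that a preconditioner tolerates random error, whereas a sampler does not. To preserve the tree distribution, the coins of a round must be drawn with probability proportional to the total tree weight of the resulting graph. This weight is a determinant, and it couples all the coins. In Section 3 we realize this determinant as the Jacobian of a bijection of a torus, and we invert the bijection with $O(\log n)$ Laplacian solves. For Theorem 1 we use the Sachdeva–Zhao solver, whose cost does not depend on the weights.

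Several ingredients have precedents:

- Absorbing a determinant into a Jacobian is the idea behind the Nicolai map [Nic80] and the Kac–Rice formula.
- Sampling through repeated noisy observations is stochastic localization [Eld13, EM22], which was used for parallel sampling in [AHL+23].
- Determinant-preserving randomization of graphs appears in [DPPR17].
- Section 6 uses Knuth–Yao trees [KY76] and two-state switches. Switches were used for tours in [AHL+23, Ana26].
- Section 7 adapts the Eulerian rescaling of [CKP+16].

## 2. Preliminaries

The Laplacian of a weighted digraph is
$$L=\sum_{e=(v,v')}w_e\,\mathbf 1_v(\mathbf 1_v-\mathbf 1_{v'})^\top .$$
An undirected edge counts as two opposite arcs, which gives the usual Laplacian. Let $L'$ be $L$ with the root's row and column deleted, and put $Z(L)=\det L'$. By the matrix-tree theorem, $Z(L)$ is the total weight of all arborescences. In the undirected case it is the total weight of all spanning trees, for any root.

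Suppose the digraph is Eulerian and strongly connected. Then $\ker L=\ker L^\top=\operatorname{span}(\mathbf 1)$, so $LL^+=L^+L$ is the projection onto $\mathbf 1^\perp$. Moreover
$$\|x\|_L^2:=x^\top Lx=\tfrac12\sum_{e=(v,v')}w_e(x_v-x_{v'})^2$$
defines a seminorm. Unmarked norms are Euclidean or spectral.

For $b\perp\mathbf 1$, a call $\mathrm{Solve}(b)$ *succeeds* if it returns $x$ with
$$\|x-L^+b\|_L\le\tfrac16\|L^+b\|_L.$$
We use two published solvers. In both statements, $\kappa$ is an arbitrary constant.

**Fact A** ([SZ23, Theorem 1.1]). For an undirected graph with arbitrary positive weights, Solve can be implemented with $O(m\log^3n\log\log n)$ work, $O(\log^2n\log\log n)$ depth, and failure probability at most $n^{-\kappa}$.

**Fact B** ([CKK+18]; see also the Eulerian solver corollary in [JSSTZ24]). For an Eulerian digraph with at most $M$ arcs and weights in $[M^{-\kappa},M^\kappa]$, Solve can be implemented in $M\log^{O(1)}M$ time with failure probability at most $M^{-\kappa}$.

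The cited form of Fact B measures weights and failure probability in the number of vertices. If there are fewer than $M^{1/3}$ vertices, we use Gaussian elimination instead. A call to either solver that exceeds its resource bound is stopped, returns $0$, and counts as a failure.

## 3. Drawing signs biased by a determinant

Let $h(t)=\operatorname{dist}(t,\mathbb Z)$ be the triangle wave. Let $\sigma(t)$ be its slope: $+1$ if $t\bmod 1\in[0,\frac12)$, and $-1$ otherwise. We apply both functions to vectors coordinatewise.

Define the *margin* $\Delta(z)=\min_i\operatorname{dist}(z_i,\frac12\mathbb Z)$. If $\|z-\tilde z\|$ is less than either $\Delta(z)$ or $\Delta(\tilde z)$, then $\sigma(z)=\sigma(\tilde z)$.

**Lemma 4.** Let $K$ be a real $N\times N$ matrix, not necessarily symmetric, with $\|K\|\le1$. For every $u\in\mathbb R^N$, the equation
$$z+\tfrac12Kh(z)=u\tag{1}$$
has a unique solution $z$. If $u$ is uniform on $[0,1)^N$, then for all $\tau\in\{\pm1\}^N$ and $\xi>0$,
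$$\Pr[\sigma(z)=\tau]=2^{-N}\det\!\big(I+\tfrac12K\operatorname{diag}\tau\big),\qquad \Pr[\Delta(z)\le\xi]\le4N\xi .$$

*Proof.* Since $h$ is 1-Lipschitz, the map $z\mapsto u-\frac12Kh(z)$ is a contraction. Hence $\Phi(z)=z+\frac12Kh(z)$ is a bijection of $\mathbb R^N$. Since $h$ is periodic, $\Phi(z+k)=\Phi(z)+k$ for all $k\in\mathbb Z^N$.

Let $B_\tau=\{z\in[0,1)^N:\sigma(z)=\tau\}$, a cube of side $\frac12$. On $B_\tau$ the map $\Phi$ is affine, with linear part $I+\frac12K\operatorname{diag}\tau$. This matrix has positive determinant, because $I+tK\operatorname{diag}\tau$ is invertible for all $t\in[0,\frac12]$.

Let $E\subseteq B_\tau$ be measurable. The sets $\Phi(E)+k=\Phi(E+k)$, for $k\in\mathbb Z^N$, are disjoint because $\Phi$ is injective. Therefore
$$\Pr[z\in E+\mathbb Z^N]=\sum_k\operatorname{vol}\big((\Phi(E)+k)\cap[0,1)^N\big)=\operatorname{vol}\Phi(E)=\det\!\big(I+\tfrac12K\operatorname{diag}\tau\big)\operatorname{vol}E .$$
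Taking $E=B_\tau$ proves the first claim.

The same identity shows that, given $\sigma(z)=\tau$, the point $z\bmod 1$ is uniform on $B_\tau$. Each coordinate is then within $\xi$ of $\frac12\mathbb Z$ with probability at most $4\xi$. A union bound proves the second claim. ∎

Now let $L$ be the Laplacian of a strongly connected Eulerian digraph on vertex set $V$. Call matrices $A,C\in\mathbb R^{N\times V}$ *admissible* if
$$\|Ax\|\le\|x\|_L\quad\text{and}\quad\|Cx\|\le\|x\|_L\qquad\text{for all }x.$$
In particular, $A\mathbf 1=C\mathbf 1=0$. Consider the following procedure.

> **Signs**$(L,A,C,J)$
>
> 1. Draw $u$ uniformly from $[0,1)^N$. Define $g(x)=\frac12A^\top h(u-Cx)-Lx$.
> 2. Set $x_0=0$. For $0\le j<J$, set $x_{j+1}=x_j+\mathrm{Solve}(g(x_j))$.
> 3. Set $\tilde z=u-Cx_J$ and return $\sigma(\tilde z)$.

**Proposition 5.** Let $A,C$ be admissible and put $K=CL^+A^\top$. Then $\|K\|\le1$. Let $z$ solve (1) for the vector $u$ drawn by Signs, and put $x^*=\frac12L^+A^\top h(z)$.

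(a) For every $\tau\in\{\pm1\}^N$,
$$\Pr[\sigma(z)=\tau]=2^{-N}\,\frac{Z\big(L+\frac12A^\top\operatorname{diag}(\tau)\,C\big)}{Z(L)}.\tag{2}$$

(b) For every $x$, we have $\|(u-Cx)-z\|\le\|x-x^*\|_L$ and
$$\tfrac12\|x-x^*\|_L\le\|L^+g(x)\|_L\le\tfrac32\|x-x^*\|_L .$$

(c) If all solves succeed, then $\|x_J-x^*\|_L\le(3/4)^J\sqrt N$.

Consequently, for a suitable $J=O(\log(N/\eta))$, Signs returns $\sigma(z)$ unless a solve fails or an event of probability at most $\eta$ occurs.

*Proof.* Let $y\in\mathbb R^N$ and $x=L^+A^\top y$. Since $A^\top y\perp\mathbf 1$, we have $Lx=A^\top y$. Thus $\|x\|_L^2=(Ax)^\top y\le\|x\|_L\|y\|$, which gives
$$\|L^+A^\top y\|_L\le\|y\|.\tag{3}$$
Admissibility of $C$ now gives $\|K\|\le1$.

(a) Let $A',C'$ be $A,C$ with the root's column deleted. With $x,y$ as above, the vector $x-x_r\mathbf 1$ vanishes at the root. Its other coordinates $x'$ satisfy $L'x'=A'^\top y$ and $C'x'=Cx$. Hence $K=C'L'^{-1}A'^\top$. By the identity $\det(I+XY)=\det(I+YX)$,
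$$\frac{\det\big(L'+\frac12A'^\top\operatorname{diag}(\tau)C'\big)}{\det L'}=\det\!\big(I+\tfrac12K\operatorname{diag}\tau\big).$$
Now apply Lemma 4.

(b) Equation (1) says that $z=u-Cx^*$, which gives the first inequality. Define $F(x)=\frac12L^+A^\top h(u-Cx)$. Then $F(x^*)=x^*$. By (3) and admissibility,
$$\|F(x)-x^*\|_L\le\tfrac12\|x-x^*\|_L.$$
Also $g(x)\perp\mathbf 1$, and $L^+g(x)$ equals $F(x)-x$ up to a multiple of $\mathbf 1$. The triangle inequality gives the other two inequalities.

(c) A successful solve gives
$$\|x_{j+1}-x^*\|_L\le\|F(x_j)-x^*\|_L+\tfrac16\|L^+g(x_j)\|_L\le\tfrac34\|x_j-x^*\|_L .$$
Initially $\|x^*\|_L\le\sqrt N$, by (3).

The last assertion follows from (b), (c) and the margin bound in Lemma 4. ∎

## 4. From signs to samples

For $X\in\{0,1\}^N$ and $\theta\in[0,1]^N$, define a product distribution on $\tau\in\{\pm1\}^N$ by
$$\ell_\theta(\tau\mid X)=2^{-N}\prod_i\Big(1+\tfrac12\tau_i(X_i-\theta_i)\Big).$$

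**Lemma 6.** Let $\nu_0$ be a distribution on $\{0,1\}^N$. For $t=1,\dots,R$, do the following:

- choose $\theta^t\in[0,1]^N$ as a function of $\tau^1,\dots,\tau^{t-1}$;
- draw $\tau^t$ from the distribution $\sum_X\nu_{t-1}(X)\,\ell_{\theta^t}(\cdot\mid X)$;
- set $\nu_t(X)\propto\nu_{t-1}(X)\,\ell_{\theta^t}(\tau^t\mid X)$.

Let $\hat X_i=1$ if $\frac1R\sum_t(2\tau_i^t+\theta_i^t)>\frac12$, and $\hat X_i=0$ otherwise. Then
$$\mathbb E\,\nu_R=\nu_0,\qquad \mathbb E\big[1-\nu_R(\hat X)\big]\le Ne^{-R/32},$$
and the law of $\hat X$ is within total variation distance $Ne^{-R/32}$ of $\nu_0$.

*Proof.* Consider a second experiment: first draw $X\sim\nu_0$, and then draw each $\tau^t$ from $\ell_{\theta^t}(\cdot\mid X)$. By Bayes' rule and induction, the sequence $(\tau^t)$ has the same law as in the statement, and $\nu_t$ is the conditional law of $X$ given $\tau^1,\dots,\tau^t$. Hence $\mathbb E\nu_R=\nu_0$ and $\mathbb E[1-\nu_R(\hat X)]=\Pr[X\ne\hat X]$.

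Given $X$ and the past, the variable $2\tau_i^t+\theta_i^t-X_i$ has mean zero and lies in an interval of length 4. By the Azuma–Hoeffding inequality,
$$\Pr[\hat X_i\ne X_i]\le\exp\Big(-\frac{2(R/2)^2}{16R}\Big)=e^{-R/32}.$$
A union bound gives $\Pr[X\neq\hat X]\le Ne^{-R/32}$, which proves the remaining claims. ∎

## 5. Spanning trees: proof of Theorem 1

Let $L_w$ be the Laplacian for weights $w$. Let $A_w$ be the matrix with one row $\sqrt{w_e}(\mathbf 1_v-\mathbf 1_{v'})^\top$ for each edge $e=\{v,v'\}$. Then $L_w=A_w^\top A_w$, so the pair $A=C=A_w$ is admissible.

Fix a constant $\kappa\ge6$. Put $\eta=n^{-\kappa}$ and $R=\lceil32\ln(2m/\eta)\rceil$. The parameter $J=O(\log n)$ is chosen in Section 5.2. The basic algorithm is as follows.

> Repeat $R$ times: compute $\tau=\mathrm{Signs}(L_w,A_w,A_w,J)$ and replace each $w_e$ by $w_e(1+\tau_e/2)$.
>
> Output a maximum-weight spanning tree $\hat T$ for the final weights.

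This already has inverse-polynomial error. We first analyze it with ideal signs, and then add two corrections that make it exact.

We use standard parallel routines for maximum-weight spanning trees (Borůvka's algorithm), and for rooting a tree and computing subtree sums and path sums (Euler tours and pointer jumping). Each takes $O(m\log^2n)$ work and $O(\log^2n)$ depth; see [JaJ92].

### 5.1 Ideal signs

Suppose each $\tau$ has exactly the law (2). Identify trees with their indicator vectors in $\{0,1\}^m$, and let $w'_e=w_e(1+\tau_e/2)$. We have $L_{w'}=L_w+\frac12A_w^\top\operatorname{diag}(\tau)A_w$. By the matrix-tree theorem, (2) equals
$$2^{-m}\frac{Z(L_{w'})}{Z(L_w)}=2^{-m}\sum_T\mu_w(T)\prod_{e\in T}\Big(1+\frac{\tau_e}2\Big)=\sum_T\mu_w(T)\,\ell_0(\tau\mid T).$$
Also $\mu_{w'}(T)\propto\mu_w(T)\,\ell_0(\tau\mid T)$. So the algorithm runs the process of Lemma 6 with $\theta^t=0$.

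Write $\nu_0$ and $\nu_R$ for the tree distributions under the input weights and the final weights. A maximum-weight spanning tree also maximizes the product of the weights, so $\hat T$ is a mode of $\nu_R$. Lemma 6 gives
$$\mathbb E\,\nu_R=\nu_0,\qquad\mathbb E\big[1-\nu_R(\hat T)\big]\le\eta/2.\tag{4}$$

### 5.2 Making the signs exact

Fix a round, with current Laplacian $L$. Let $L_0$ be the Laplacian of a maximum-weight spanning tree for the current weights. The tree path joining the ends of an edge $e$ has fewer than $n$ edges, each of weight at least $w_e$. By Cauchy–Schwarz,
$$L_0\preceq L\preceq mn\,L_0 .$$

After running Signs, put $b=g(x_J)$ and compute $\delta=2\sqrt{b^\top L_0^+b}$. This needs only subtree sums: $b^\top L_0^+b=\sum_f b(V_f)^2/w_f$, where $f$ ranges over tree edges and $b(V_f)$ is the sum of $b$ over one side of $f$.

Since $\|L^+b\|_L^2=b^\top L^+b$, Proposition 5(b) gives
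$$\|\tilde z-z\|\le\delta\le3\sqrt{mn}\,\|x_J-x^*\|_L ,$$
whether or not the solves succeeded. We *accept* if $\Delta(\tilde z)>\delta$. In that case $\sigma(\tilde z)=\sigma(z)$ with certainty.

By Proposition 5(c), we can choose $J=O(\log n)$ so that $\delta\le\eta/(16m)$ whenever all solves succeed. By Fact A, we can make the probability that some solve fails at most $\eta/2$. If all solves succeed and we do not accept, then $\Delta(z)\le2\delta\le\eta/(8m)$. By Lemma 4 this has probability at most $\eta/2$. So we accept with probability at least $1-\eta$.

If we do not accept, we keep the *same* $u$ and run a slow sequential routine. Compute $K$ by Gaussian elimination, and iterate
$$z^{(0)}=u,\qquad z^{(j+1)}=u-\tfrac12Kh(z^{(j)}).$$
Then $\|z^{(j)}-z\|\le2^{-j}\sqrt m$. Stop as soon as $\Delta(z^{(j)})>2^{-j}\sqrt m$, and return $\sigma(z^{(j)})$, which equals $\sigma(z)$.

The test at step $j$ can fail only if $\Delta(z)\le2^{1-j}\sqrt m$. By Lemma 4, the unconditional expected number of slow iterations is therefore at most
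$$\sum_{j\ge0}\min\{\eta,\;8m^{3/2}2^{-j}\}=O(\eta\log n).$$
The setup and each iteration cost $O(n^5)$. So the slow routine adds $O(1)$ expected work and depth.

With this correction, every round returns $\sigma(z)$ almost surely. Its signs thus have exactly the law (2), and (4) holds.

### 5.3 Making the output exact

Now let $w$ denote the final weights. Let $\hat T[e]$ be the path in $\hat T$ between the ends of $e$. Compute
$$S=\sum_{e\notin\hat T}\ \sum_{f\in\hat T[e]}\frac{w_e}{w_f},\qquad q=\min\{1,S\}.$$
Writing $\pi=\nu_R(\hat T)$, we claim that
$$1-\pi\le q\le2(1-\pi).\tag{5}$$

For the lower bound, let $L$ and $L_0$ be the Laplacians of the graph and of $\hat T$. The matrix $M=L_0'^{-1/2}(L'-L_0')L_0'^{-1/2}$ is positive semidefinite. Its trace is $S$, because effective resistances in a tree add along paths. Hence $1/\pi=\det(I+M)\le e^S$, and so $\pi\ge1-S$.

For the upper bound, the trees $\hat T+e-f$ indexed by the double sum are distinct, and each has probability $\pi w_e/w_f$. Hence $\pi S\le1-\pi$. This proves the bound when $\pi\ge\frac12$, and it is trivial otherwise.

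With probability $1-q$, we output $\hat T$. With probability $q$, we output a sample from
$$\nu'(T)=\frac{\nu_R(T)-(1-q)\mathbf 1[T=\hat T]}{q},$$
which is a probability distribution by (5).

We sample from $\nu'$ sequentially, one edge at a time. The $\nu_R$-probability of any pattern of included and excluded edges can be computed by contraction, deletion and the matrix-tree theorem. This also gives its $\nu'$-probability. The total cost is $O(mn^3)=O(n^5)$. By (4) and (5), it is paid with probability $\mathbb Eq\le\eta$.

Given the final weights, the output has law $\nu_R$. By (4), its unconditional law is exactly $\nu_0$.

### 5.4 Cost

Apart from the slow routines, the cost is dominated by $RJ=O(\log^2n)$ calls to Fact A. This gives the stated work and depth. The slow routines add $O(\log n)$ in expectation. The probability that any of them runs is at most $(R+1)n^{-\kappa}$, and $\kappa$ can be any large constant. This proves Theorem 1. ∎

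## 6. Eulerian digraphs: proof of Theorem 2(a)

Reweighting individual arcs would destroy the Eulerian property. Instead, we rewrite the digraph so that blocks of vertices can be eliminated by binary choices that keep it Eulerian. We eliminate the whole digraph in $O(\log m)$ phases, and then build the arborescence backwards.

### 6.1 Networks

A *network* is a directed multigraph whose weights lie in $\{1,2,4,\dots\}$. It has one root $\rho$, with one in-arc and one out-arc, both of weight 1. Every other node has one of three types, for some $\omega$ depending on the node:

- a *merge* has two in-arcs of weight $\omega$ and one out-arc of weight $2\omega$;
- a *split* has one in-arc of weight $2\omega$ and two out-arcs of weight $\omega$;
- a *relay* has one in-arc and one out-arc, both of weight $\omega$.

Networks are Eulerian. All arborescences of a network $D$ have the same weight, because the out-arcs of each node have equal weights. Let $\operatorname{arb}(D)$ be their number. It is positive exactly when $D$ is strongly connected.

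In a strongly connected network we can *suppress* the relays, replacing each maximal path through relays by one arc. This takes linear time and gives a bijection on arborescences.

**Lemma 7.** Under hypothesis (a), sampling from $\mu_w$ reduces in $\widetilde O(m)$ time to sampling a uniform arborescence of a strongly connected network with $O(m\log m)$ arcs and maximum weight $2^k$, where $k=O(\log m)$.

*Proof.* Add a new root $\rho$ and unit arcs $r\to\rho$ and $\rho\to r$. The arborescences toward $\rho$ are exactly the arborescences of $G$ toward $r$, extended by the arc $r\to\rho$.

Let $2^k$ be the least power of two that is at least every weighted degree. Add a loop at each $v\ne\rho$, where needed, to raise its degree to $2^k$. Loops belong to no arborescence. Next, replace each arc by parallel arcs whose weights are the terms of its binary expansion. Mapping these copies back to the original arc preserves the arborescence distribution. The resulting digraph $G_1$ has $O(mk)$ arcs.

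Suppose that a vertex $v\ne\rho$ of $G_1$ has more than one out-arc. The weights of these arcs are powers of two with sum $2^k$, so the smallest weight $\omega$ occurs at least twice. Move the tails of two such arcs to a new split, and add an arc of weight $2\omega$ from $v$ to that split. Repeat until $v$ has one out-arc. Treat the in-arcs in the same way, using merges. Now $v$ is a relay. Doing this at every vertex gives a strongly connected network with $O(mk)$ arcs.

Choose an out-arc uniformly and independently at every split. The path from $v$ through its splits selects an out-arc $e$ of $v$ in $G_1$ with probability $w_e/2^k$, independently for different $v$. Every new node leads to a vertex of $G_1$. So the choices form an arborescence of the network exactly when the selected arcs form an arborescence of $G_1$. Conditioning on this event proves the lemma. ∎

### 6.2 One elimination phase

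Let $D$ be a strongly connected network without relays, with maximum weight $2\omega\ge2$. Consider an arc of weight $2\omega$. Its tail is not the root. Its tail is not a split either, since the in-arc of that split would be heavier. So its tail is a merge, and similarly its head is a split.

Call such a merge–split pair a *switch*. Distinct switches share no node. Number them $s=1,\dots,N$.

For each switch, subdivide the two in-arcs of its merge by new relays $a_s,b_s$. Subdivide the two out-arcs of its split by new relays $c_s,d_s$. An arc that both leaves a switch and enters a switch is subdivided twice, with the $c$ or $d$ relay first. All $4N$ relays are thus distinct.

To *resolve* switch $s$ with a bit $X_s$, delete its merge and its split, and add two arcs of weight $\omega$:
$$a_s\to c_s,\ \ b_s\to d_s\quad\text{if }X_s=1;\qquad\quad a_s\to d_s,\ \ b_s\to c_s\quad\text{if }X_s=0.$$

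Let $D_X$ be the network obtained by resolving all switches according to $X\in\{0,1\}^N$. Its maximum weight is at most $\omega$. If it is strongly connected, then suppressing its relays leaves fewer arcs than $D$ had. As in [SZ23], each remaining arc is a walk between surviving nodes through the eliminated block.

Define
$$\nu_D(X)\propto\operatorname{arb}(D_X).$$

**Lemma 8 (elimination).** The distribution $\nu_D$ is well defined. If $D$ has $O(m\log m)$ arcs and weights $m^{O(1)}$, then one can sample from $\nu_D$ in $\widetilde O(m)$ time, to within any fixed inverse-polynomial total variation distance.

*Proof.* For $p\in[0,1]^N$, define a digraph $D_p$ as follows. Delete the merge and split of every switch $s$. Add the arcs $a_s\to c_s$ and $b_s\to d_s$ with weight $\omega p_s$, and the arcs $a_s\to d_s$ and $b_s\to c_s$ with weight $\omega(1-p_s)$.

This digraph is Eulerian, and it is strongly connected when $p\in(0,1)^N$. Its Laplacian $L(p)$ is affine in $p$, with
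$$\frac{\partial L}{\partial p_s}=\omega\,(\mathbf 1_{a_s}-\mathbf 1_{b_s})(\mathbf 1_{d_s}-\mathbf 1_{c_s})^\top .\tag{6}$$
This matrix has rank one, so $Z(p):=Z(L(p))$ is affine in each $p_s$ separately. Consequently
$$Z(p)=\sum_{X\in\{0,1\}^N}\mathrm{Ber}_p(X)\,Z(X),\qquad \mathrm{Ber}_p(X)=\prod_sp_s^{X_s}(1-p_s)^{1-X_s}.$$

For $p\in(0,1)^N$ we have $Z(p)>0$, so $\nu^p(X)=\mathrm{Ber}_p(X)Z(X)/Z(p)$ is a probability distribution. The common weight of the arborescences of $D_X$ does not depend on $X$. Hence $Z(X)\propto\operatorname{arb}(D_X)$, and $\nu_D=\nu^p$ for $p=\frac12\mathbf 1$.

We run the process of Lemma 6 starting from this $p$, always taking $\theta$ to be the current $p$. Given signs $\tau$, put
$$p'_s=p_s+\tfrac12\tau_s\,p_s(1-p_s).$$
Checking the two values of each $X_s$ shows that
$$\mathrm{Ber}_p(X)\,\ell_p(\tau\mid X)=2^{-N}\mathrm{Ber}_{p'}(X).$$
Thus the updated distribution is $\nu^{p'}$, and Lemma 6 requires us to draw $\tau$ with probability $2^{-N}Z(p')/Z(p)$.

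Let $A$ and $C$ have rows
$$A_s=\sqrt{\omega p_s(1-p_s)}\,(\mathbf 1_{a_s}-\mathbf 1_{b_s})^\top,\qquad C_s=\sqrt{\omega p_s(1-p_s)}\,(\mathbf 1_{d_s}-\mathbf 1_{c_s})^\top .$$
By (6), $L(p')=L(p)+\frac12A^\top\operatorname{diag}(\tau)C$. So the required law of $\tau$ is exactly (2).

We check that $A,C$ are admissible. Dropping the index $s$, the four arcs of one switch contribute
$$\tfrac\omega2\Big[p(x_a-x_c)^2+(1-p)(x_b-x_c)^2+p(x_b-x_d)^2+(1-p)(x_a-x_d)^2\Big]$$
to $\|x\|_{L(p)}^2$. We use the inequality
$$p\alpha^2+(1-p)\beta^2\ge p(1-p)(\alpha-\beta)^2,$$
whose two sides differ by $(p\alpha+(1-p)\beta)^2$. Pairing terms 1 with 2 and 3 with 4 bounds the contribution below by $(A_sx)^2$. Pairing terms 1 with 4 and 2 with 3 bounds it below by $(C_sx)^2$. Summing over the switches proves admissibility.

Each round decreases $p_s$ and $1-p_s$ by a factor of at most 2. During $R=O(\log m)$ rounds, all weights therefore stay between $m^{-O(1)}$ and $m^{O(1)}$. By Proposition 5 and Fact B, each round takes $\widetilde O(m)$ time and errs with arbitrarily small inverse-polynomial probability. We return the vector $\hat X$ of Lemma 6. ∎

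**Lemma 9 (back substitution).** Suppose that $X\sim\nu_D$ and that, given $X$, $T$ is a uniform arborescence of $D_X$. From $(X,T)$ one can generate a uniform arborescence of $D$ in $O(|D|\log|D|)$ time, where $|D|$ is the number of arcs.

*Proof.* We keep all the subdividing relays until the end. Let $\Omega_s$ be the set of pairs consisting of bits $X_1,\dots,X_s$ and an arborescence of the network in which just the first $s$ switches are resolved by these bits. By the definition of $\nu_D$, the pair $(X,T)$ is uniform on $\Omega_N$. It suffices to turn a uniform element of $\Omega_s$ into a uniform element of $\Omega_{s-1}$.

Define the *outside data* of an element of either set to consist of:

- the bits $X_1,\dots,X_{s-1}$;
- the chosen out-arcs of all non-root nodes other than $a_s$, $b_s$, and the merge and split of switch $s$.

Fix outside data that contain no cycle; other data have no extension in either set. Following the chosen arcs, each of $c_s,d_s$ leads to exactly one of $\rho,a_s,b_s$. Call it *good* if it leads to $\rho$. Let $j\in\{0,1,2\}$ be the number of good nodes among $c_s,d_s$.

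In $\Omega_{s-1}$, the only remaining choice is the out-arc of the split. It gives an arborescence exactly when it points to a good node. So there are $j$ extensions.

In $\Omega_s$, the only remaining choice is the bit $X_s$.

- If $j=2$, both values give arborescences.
- If $j=0$, neither does.
- If $j=1$, the bad node leads to one of $a_s,b_s$, and that relay must be joined to the good node. Exactly one value of $X_s$ does this, and it gives an arborescence.

Again there are $j$ extensions.

Hence the outside data have the same law under the uniform distributions on $\Omega_s$ and $\Omega_{s-1}$. We keep the outside data, restore the switch, and point its split to a uniformly random good node. The result is uniform on $\Omega_{s-1}$.

This step uses two cuts, two find-root queries and four links in a rooted forest. Each takes $O(\log|D|)$ amortized time with dynamic trees [ST83]. ∎

### 6.3 The algorithm

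Start with the network of Lemma 7 and suppress its relays. While the maximum weight exceeds 1, draw $X$ by Lemma 8, replace $D$ by $D_X$, and suppress the relays.

After at most $k$ phases, all weights equal 1. There are then no merges or splits, so the network is a single loop at $\rho$. Its only arborescence is empty. Apply Lemma 9 to the phases in reverse order, and map the result to $G$ by Lemma 7.

If every $X$ had exactly the law $\nu_D$, then all the networks would be strongly connected and the output would have exactly the law $\mu_w$. Run Lemma 8 with error at most $m^{-\kappa}/k$ per phase. If a disconnected network ever occurs, output an arbitrary arborescence of $G$. Coupling the actual and ideal algorithms phase by phase bounds the total variation error by $m^{-\kappa}$.

There are $O(\log m)$ phases, and every network has $O(m\log m)$ arcs. The total time is $\widetilde O(m)$. This proves Theorem 2(a). ∎

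**Proof of Corollary 3.** Fix an arc $e_0$ with tail $r$. The BEST bijection [AB51] identifies Eulerian tours with the following data:

- an arborescence $T$ toward $r$;
- an ordering of the out-arcs at each vertex, with $e_0$ first at $r$ and the arc of $T$ last at every other vertex.

The tour starts at $r$ and always takes the first unused out-arc. The number of allowed orderings does not depend on $T$. So we sample $T$ by Theorem 2(a) with unit weights, choose the orderings uniformly, and follow the tour. ∎

## 7. Polynomial hitting time: proof of Theorem 2(b)

Scaling all out-arcs of one vertex does not change $\mu_w$. Neither does adding or deleting arcs out of $r$. We use these operations, followed by rounding, to reduce to part (a).

Delete the arcs out of $r$. In this section $n\le m$ is the number of non-root vertices, and $H=m^\kappa$. Let $P(e)$ be the transition probability of arc $e$. Define a matrix $Q$ on the non-root vertices by $Q_{v'v}=\sum_{e:v\to v'}P(e)$. Its column sums are at most 1.

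Let $\Gamma=(I-Q)^{-1}=\sum_{j\ge0}Q^j$. Column $v$ of $\Gamma$ sums to the expected hitting time of $r$ from $v$. Hence $\Gamma\mathbf 1\le nH\mathbf 1$. Here and below, inequalities between vectors or matrices are entrywise.

**Lemma 10.** In $\widetilde O(m)$ time, with any fixed inverse-polynomial failure probability, one can find $y$ with $0<y\le2nH\mathbf 1$ and $(I-Q)y\ge\frac12\mathbf 1$.

*Proof.* For $\lambda>0$, let $M_\lambda=(1+\lambda)I-Q$. The Neumann series gives
$$(1+\lambda)^{-1}I\le M_\lambda^{-1}\le\Gamma,\qquad\|M_\lambda^{-1}\|_{1\to1}\le1/\lambda .$$
Call $y$ *$\lambda$-good* if $\frac34\mathbf 1\le M_\lambda y\le\frac54\mathbf 1$. Such a vector satisfies $\frac{3}{4(1+\lambda)}\le y_v\le2nH$ for all $v$.

For $\lambda=4n$, the vector $\mathbf 1/(1+\lambda)$ is $\lambda$-good, because $Q\mathbf 1\le n\mathbf 1$. We halve $\lambda$ repeatedly, maintaining a good vector, until $\lambda\le1/(8nH)$. This takes $O(\log m)$ halvings. At the end,
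$$(I-Q)y=M_\lambda y-\lambda y\ge\tfrac12\mathbf 1.$$

It remains to implement one halving. Let $y$ be $\lambda$-good. The matrix $M_\lambda\operatorname{diag}(y)$ has nonpositive off-diagonal entries. Its row sums are at least $\frac34$, and its $v$-th column sum is at least $\lambda y_v$.

This matrix therefore equals $L'$ for a strongly connected Eulerian digraph. The off-diagonal entries give the arcs between non-root vertices, the row sums give arcs to the root, and the column sums give arcs from the root. All weights lie between $m^{-O(1)}$ and $m^{O(1)}$. Every vertex is adjacent to the root, so on vectors vanishing at the root, $\|\cdot\|_L$ and $\|\cdot\|_1$ agree up to a factor $m^{O(1)}$.

Applying Fact B to successive residuals $O(\log m)$ times thus solves any system $M_\lambda x=b$ in $\widetilde O(m)$ time, to any inverse-polynomial relative error in $\ell_1$.

The map $x\mapsto M_\lambda^{-1}(\mathbf 1+\frac\lambda2x)$ is a $\frac12$-contraction in $\ell_1$. Its fixed point is $M_{\lambda/2}^{-1}\mathbf 1$, which has $\ell_1$-norm at most $nH$. Starting from $0$, apply this map $O(\log m)$ times, each time with $\ell_1$-error at most $1/(100n)$. The result is within $1/(16n)$ of the fixed point. Since $\|M_{\lambda/2}\|_{1\to1}\le4n$, it is $(\lambda/2)$-good. ∎

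Take $y$ from Lemma 10 and let $\Lambda=8m^{\kappa+1}$. Give each arc $e$ with tail $v$ the integer weight
$$\hat w_e=\lfloor\Lambda y_vP(e)\rfloor,$$
and discard arcs of weight zero. At each $v\ne r$, the out-weight exceeds the in-weight by at least $\Lambda/2-m>0$. Add an arc $r\to v$ whose weight is this excess.

The new digraph is balanced at every $v\neq r$, and hence also at $r$. Being Eulerian and connected, it is strongly connected. It has $O(m)$ arcs and integer weights $m^{O(1)}$, so part (a) applies to it.

It remains to compare its arborescence distribution $\hat\mu$ with $\mu_w$. We have
$$\hat\mu(T)\propto\mu_w(T)\prod_{e\in T}\phi_e,\qquad\phi_e=\frac{\hat w_e}{\Lambda y_vP(e)}\in[0,1],\qquad1-\phi_e\le\frac1{\Lambda y_vP(e)}.$$
Thus $\hat\mu$ is the law of $T\sim\mu_w$ conditioned on every arc of $T$ surviving, where arc $e$ survives independently with probability $\phi_e$. It follows that
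$$d_{TV}(\hat\mu,\mu_w)\le\sum_e\Pr_{\mu_w}[e\in T]\,(1-\phi_e).$$

For the weights $P$, the matrix $L'$ is $(I-Q)^\top$. Let $e=(v,v')$, and set $\Gamma_{vr}=0$. Differentiating $\log\det L'$ with respect to the weight of $e$ gives
$$\Pr_{\mu_w}[e\in T]=P(e)\,(\Gamma_{vv}-\Gamma_{vv'})\le P(e)\,\Gamma_{vv}.$$
Also $y=\Gamma(I-Q)y\ge\frac12\Gamma\mathbf 1$, so $\Gamma_{vv}\le2y_v$. Therefore
$$d_{TV}(\hat\mu,\mu_w)\le 2m/\Lambda=m^{-\kappa}/4.$$
Running Lemma 10 and part (a) with error at most $m^{-\kappa}/4$ each completes the proof of Theorem 2. ∎

## References

- [AB51] T. van Aardenne-Ehrenfest, N. G. de Bruijn. Circuits and trees in oriented linear graphs. *Simon Stevin*, 1951.
- [ACV24] N. Anari, S. Chewi, T.-D. Vuong. Fast parallel sampling under isoperimetry. COLT 2024.
- [AH26] N. Anari, A. Haqi. Fast spanning tree sampling in Broadcast Congested Clique. arXiv:2603.25018.
- [AHL+23] N. Anari, Y. Huang, T. Liu, T.-D. Vuong, B. Xu, K. Yu. Parallel discrete sampling via continuous walks. STOC 2023.
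- [AHSS21] N. Anari, N. Hu, A. Saberi, A. Schild. Sampling arborescences in parallel. ITCS 2021.
- [ALOVV21] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, T.-D. Vuong. Log-concave polynomials IV: approximate exchange, tight mixing times, and near-optimal sampling of forests. STOC 2021.
- [ALV22] N. Anari, Y. P. Liu, T.-D. Vuong. Optimal sublinear sampling of spanning trees and determinantal point processes via average-case entropic independence. FOCS 2022.
- [Ana26] N. Anari. Sampling directed Eulerian tours in $\widetilde O(m^{3/2})$ time. arXiv:2605.29566.
- [CKK+18] M. B. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. B. Rao, A. Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018.
- [CKP+16] M. B. Cohen, J. Kelner, J. Peebles, R. Peng, A. Sidford, A. Vladu. Faster algorithms for computing the stationary distribution, simulating random walks, and more. FOCS 2016.
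- [CMN96] C. Colbourn, W. Myrvold, E. Neufeld. Two algorithms for unranking arborescences. *J. Algorithms*, 1996.
- [DPPR17] D. Durfee, J. Peebles, R. Peng, A. B. Rao. Determinant-preserving sparsification of SDDM matrices with applications to counting and sampling spanning trees. FOCS 2017.
- [Eld13] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *GAFA*, 2013.
- [EM22] A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inf. Theory*, 2022.
- [JaJ92] J. JáJá. *An Introduction to Parallel Algorithms*. Addison-Wesley, 1992.
- [JSSTZ24] A. Jambulapati, S. Sachdeva, A. Sidford, K. Tian, Y. Zhao. Eulerian graph sparsification by effective resistance decomposition. arXiv:2408.10172.
- [KY76] D. Knuth, A. Yao. The complexity of nonuniform random number generation. In *Algorithms and Complexity*, 1976.
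- [Nic80] H. Nicolai. On a new characterization of scalar supersymmetric theories. *Phys. Lett. B*, 1980.
- [Sch18] A. Schild. An almost-linear time algorithm for uniform random spanning tree generation. STOC 2018.
- [ST83] D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
- [SZ23] S. Sachdeva, Y. Zhao. A simple and efficient parallel Laplacian solver. SPAA 2023.
- [Ten95] S.-H. Teng. Independent sets versus perfect matchings. *Theoret. Comput. Sci.*, 1995.
- [Wil96] D. B. Wilson. Generating random spanning trees more quickly than the cover time. STOC 1996.
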